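\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\title{Sharp relative volume comparison of Ricci flow\\ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the optimal constant $\kappa(m,A)$ in the relative volume comparison of Tian and Zhang is $e^{-\sqrt{(m-1)/2}\,A}$, up to a dimensional factor. We also weaken their space-time Ricci bound to a lower bound at the initial time and a scalar curvature bound on one worldline. The method gives a Bishop-Gromov inequality for time slices of Ricci flow, with a dimensional constant and the optimal hyperbolic model, for all radii and with no assumption on the Ricci curvature. As an application, the volume entropy is non-increasing along any closed Ricci flow, at a sharp rate.
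\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to find the optimal form of the relative volume comparison for Ricci flow due to Tian and Zhang \cite{TZ}. We show that a flow which has run for time $T$ obeys the Bishop-Gromov inequality, up to a dimensional factor, as if its Ricci curvature were at least $-\frac1{2T}$. The only hypothesis is an upper bound for the scalar curvature on the smaller ball. The same estimate determines the best constant in the theorem of Tian and Zhang. We then apply the method to the volume entropy.

Throughout, $M$ is a closed connected manifold of dimension $m\ge2$, and $g(t)$ solves Hamilton's Ricci flow \cite{Ha}
\[
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t)).
\]
We write $d_t$, $B_t$, $\vol_t$ and $dv_t$ for the distance, balls, volume and measure of $g(t)$. The scalar curvature is $R$, and $R_+=\max(R,0)$.

Perelman \cite[Theorem 8.2]{Pe} proved that non-collapsing propagates from a parabolic region of bounded curvature to any bounded distance. Q.~Zhang \cite{Zh} and Wang \cite{Wa} weakened his curvature assumptions. Tian and Zhang obtained a relative version, which remains useful when the flow collapses.

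\begin{theorem}[Tian-Zhang \cite{TZ}]\label{TZ}
Let $g(t)$, $0\le t\le r_0^2$, be a Ricci flow on $M$ with
\begin{equation}\label{TZ hyp}
|\Ric|\le r_0^{-2}\quad\mbox{on }B_0(x_0,r_0)\times[0,r_0^2].
\end{equation}
Let $A\ge1$ and $r\le r_0$. Suppose $R(\cdot,r_0^2)\le r^{-2}$ on a ball $B_{r_0^2}(x,r)\subset B_{r_0^2}(x_0,Ar_0)$. Then
\begin{equation}\label{comparison}
\frac{\vol_{r_0^2}B_{r_0^2}(x,r)}{r^m}\ \ge\ \kappa\,\frac{\vol_0B_0(x_0,r_0)}{r_0^m},
\end{equation}
where $\kappa=\exp\big(-C(m)e^{C(m)A^2}\big)$.
\end{theorem}

Much of the later progress rests on Bamler's estimates \cite{Ba} for the pointed Nash entropy of Hein and Naber \cite{HN}. These bound the volume of a ball of radius $A\sqrt t$ by the entropy, with a factor $e^{CA^2}$. Jian and Song \cite[Proposition 3.1]{JS} compared two balls of radius $r_0$ in the final time slice, with constant $c(m)e^{-\sqrt mA}$, assuming $|R|\le r_0^{-2}$ everywhere; see also \cite{CL}. Chan, Ma and Zhang \cite[Theorem 1.1]{CMZ} proved a local Sobolev inequality with the same exponent $\sqrt m$. Jian \cite{Ji} showed that a scalar curvature bound on the worldline of $x_0$ suffices in Perelman's theorem, if the flow also exists on $[-r_0^2,0]$; see also \cite{CMZ}. His distance estimate involves the entropy itself, so it does not give (\ref{comparison}) for collapsed flows. Under a global scalar curvature bound, exponential volume growth of non-collapsed flows is proved in \cite[Lemma 2.1]{BZ2}, and distance distortion and volume doubling are treated in the recent preprint \cite{DD}. The K\"ahler-Ricci flow conjecture which motivated \cite{TZ} has been proved by Lee, Tosatti and Zhang \cite{LTZ}, and we do not return to it.

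We fix the notation
\[
h=\sqrt{\frac{m-1}{2}}.
\]
Our main result is the following.

\begin{theorem}\label{main}
For any $m\ge2$ and $\Lambda\ge0$ there is $c(m,\Lambda)>0$ with the following property. Let $g(t)$, $0\le t\le r_0^2$, be a Ricci flow on $M$ such that
\begin{gather}
\Ric(g(0))\ge-r_0^{-2}\quad\mbox{on }B_0(x_0,r_0),\label{initial}\\
\int_0^t\sqrt{R_+(x_0,s)}\,ds\le\Lambda\sqrt t\quad\mbox{for }0<t\le r_0^2.\label{worldline}
\end{gather}
If $d_{r_0^2}(x_0,x)\le Ar_0$, $r\le r_0$ and $R(\cdot,r_0^2)\le r^{-2}$ on $B_{r_0^2}(x,r)$, then {\rm(\ref{comparison})} holds with
\[
\kappa=c(m,\Lambda)\,e^{-hA}.
\]
\end{theorem}

\begin{remark}
Condition (\ref{TZ hyp}) implies (\ref{initial}) and (\ref{worldline}) with $\Lambda=\sqrt m$. Even under (\ref{TZ hyp}), no constant larger than $C(m)e^{-hA}$ is possible (Proposition \ref{sharp}). So the best constant in Theorem \ref{TZ} is $e^{-hA}$ up to a dimensional factor. Neither (\ref{initial}) nor (\ref{worldline}) can be omitted (Proposition \ref{necessary}).
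\end{remark}

\begin{remark}\label{history}
If the flow exists on $[-r_0^2,r_0^2]$, as in \cite{Ji}, then (\ref{initial}) is not needed, and (\ref{worldline}) is needed only for $t=r_0^2$. This is a relative version of Jian's theorem.
\end{remark}

Within one time slice no hypothesis at a base point is required. Put $k_T=(2(m-1)T)^{-1/2}$, and let $\mathbb H_T$ be the $m$-dimensional hyperbolic space of curvature $-k_T^2$. It is the time $T$ slice of the expanding solution $2(m-1)t\,g_{hyp}$. Let $V_T(r)$ be the volume of a ball of radius $r$ in $\mathbb H_T$.

\begin{theorem}\label{BG}
Let $g(t)$, $0\le t\le T$, be any Ricci flow on $M$, and let $0<r\le\rho<\infty$. If $R(\cdot,T)\le r^{-2}+T^{-1}$ on $B_T(x,r)$, then
\begin{equation}\label{BG ineq}
\frac{\vol_TB_T(x,\rho)}{V_T(\rho)}\ \le\ C(m)\,\frac{\vol_TB_T(x,r)}{V_T(r)}.
\end{equation}
In particular $\vol_TB_T(x,\rho)\le C(m)V_T(\rho)$ for all $x$ and $\rho$, with no curvature assumption.
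\end{theorem}

For $\rho\le\sqrt T$ this follows from \cite{Ba,CMZ}; the new content is the exact order of growth in $\rho$. Closed hyperbolic manifolds of large injectivity radius show that the model $V_T$ is optimal.

We do not know whether the last bound in Theorem \ref{BG} holds with $C(m)=1$. We prove that it does after an average over the radius. Let $p_\sigma(u)$ be the heat kernel, at time $\sigma$ and distance $u$, of the hyperbolic space of curvature $-1$ and dimension $m-1$ (the real line if $m=2$).

\begin{theorem}\label{exact}
For any Ricci flow $g(t)$, $0\le t\le T$, on $M$, any $x\in M$, $o\in\mathbb H_T$ and $\sigma>0$,
\[
\int_Mp_\sigma\big(k_Td_T(x,y)\big)\,dv_T(y)\ \le\ \int_{\mathbb H_T}p_\sigma\big(k_Td(o,y)\big)\,dv(y).
\]
\end{theorem}

Our application concerns the volume entropy $\Ent(g)=\lim_{\rho\to\infty}\rho^{-1}\log\vol\widetilde B(x,\rho)$, where $\widetilde B$ denotes a ball in the universal cover. Manning \cite{Ma} proved that it decreases along the normalized flow on negatively curved surfaces. Butt, Erchenko and Humbert \cite{BEH} proved the same in higher dimensions near a hyperbolic metric. For the unnormalized flow we need no assumption.

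\begin{theorem}\label{entropy}
Along any Ricci flow on $M$, with the convention $0^{-2}=\infty$,
\[
\Ent(g(t))^{-2}\ \ge\ \Ent(g(0))^{-2}+\frac{2t}{m-1}.
\]
In particular $\Ent(g(t))$ is non-increasing, and $\Ent(g(t))\le h/\sqrt t$.
\end{theorem}

Equality holds in the displayed inequality for hyperbolic metrics. (The opposite monotonicity is asserted in \cite{Va} under a non-collapsing hypothesis, but the entropy of an expanding hyperbolic metric strictly decreases.) The bound $\Ent\le h/\sqrt t$ does not follow from $R\ge-\frac m{2t}$ alone, by the examples of Kazaras, Song and Xu \cite{KSX}. It yields Schoen's volume conjecture \cite{Sc} for metrics whose Ricci flow exists for all time.

\begin{corollary}\label{schoen}
Suppose $m\ge3$ and $M$ carries a metric $g_{hyp}$ of curvature $-1$. If $R(g)\ge-m(m-1)$ and the Ricci flow starting at $g$ exists on $[0,T]$, then
\[
\vol(M,g)\ \ge\ \Big(1+\frac1{2(m-1)T}\Big)^{-m/2}\vol(M,g_{hyp}).
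\]
\end{corollary}

The paper is organized as follows. Section 2 relates the volumes in (\ref{comparison}) to the Nash entropy. Section 3 contains the main new tool, a sharp differential inequality for $d_t^2(x,y)$ in which the Jacobian of the exponential map appears. It says that fast volume growth forces distances to expand. In Section 4 we run this backwards in time: if the growth were faster than hyperbolic, the distances would be used up before time $0$. This proves Theorems \ref{main} and \ref{BG}. Section 5 proves Theorems \ref{exact} and \ref{entropy}. Section 6 gives the examples and an open problem.

\section{Nash entropy and Ricci flow}

Unless stated otherwise, flows start at time $0$, and $C,c$ denote positive constants depending only on $m$. Put $\Box=\partial_t-\triangle$. By the maximum principle, $R\ge-\frac m{2t}$, and solutions of $\Box u=0$ preserve gradient bounds.

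Let $K(x,t;y,s)$ be the heat kernel. For $\tau=t-s>0$ consider the probability measure
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dv_s=(4\pi\tau)^{-m/2}e^{-f}dv_s,
\]
and put $\nu_{x,t;t}=\delta_x$. The pointed Nash entropy is $\N_{x,t}(\tau)=\int f\,d\nu_{x,t;s}-\frac m2$. We write
\[
\N_s^*(x,t)=\N_{x,t}(t-s),\qquad \N(x,t)=\N_{x,t}(t/2).
\]

\subsection{Basic estimates}

We quote Corollary 3.7, Propositions 5.2 and 5.13, and Theorems 5.9, 7.1 and 8.1 of \cite{Ba}, inserting the bound $R(\cdot,s)\ge-\frac m{2s}$.

\begin{lemma}[Bamler]\label{bamler}
Let $0<s<t$, $\tau=t-s$ and $\nu=\nu_{x,t;s}$.
\begin{itemize}
\item[\rm(a)] $\iint d_s^2\,d\nu\,d\nu\le C\tau$.
\item[\rm(b)] $\N_{x,t}(\tau)\le0$ and $-\frac m{2\tau}-\frac m{2s}\le\frac d{d\tau}\N_{x,t}(\tau)\le0$.
\item[\rm(c)] $|\nabla\N_s^*|^2\le\frac m{2\tau}+\frac m{2s}$ and $-\frac m{2\tau}\le\Box\N_s^*\le0$.
\item[\rm(d)] If $s\ge t/2$, then $K(x,t;\cdot,s)\le C\tau^{-m/2}e^{-\N_{x,t}(\tau)}$, and
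\[
\tau\int(|\nabla f|^2+R)\,d\nu\le\frac m2,\qquad\int\Big(f-\N_{x,t}(\tau)-\frac m2\Big)^2d\nu\le2m.
\]
\item[\rm(e)] $\vol_tB_t(x,A\sqrt t)\le e^{CA^2}\,t^{m/2}e^{\N(x,t)}$ for $A\ge1$.
\end{itemize}
\end{lemma}

\begin{corollary}
For $0<s<t$ and $x,z\in M$,
\begin{gather}
|\N(z,s)-\N(x,t)|\le\sqrt{\frac{2m}s}\int d_s(z,\cdot)\,d\nu_{x,t;s}+\frac m2\log\frac{2t}s,\label{harnack}\\
K(x,t;\cdot,s)\le Ce^{-\N(x,t)}\Big(\frac t{s(t-s)}\Big)^{m/2}.\label{kernel}
\end{gather}
\end{corollary}

\begin{proof}
By (c) and (b) respectively, both
\[
\N^*_{s/2}(x,t)-\int\N(\cdot,s)\,d\nu_{x,t;s}\qquad\mbox{and}\qquad\N^*_{s/2}(x,t)-\N(x,t)
\]
lie in $[-\frac m2\log\frac{2t}s,0]$. By (c), $\N(\cdot,s)$ is $\sqrt{2m/s}$-Lipschitz. This gives (\ref{harnack}).

For $s\ge t/2$, (\ref{kernel}) follows from (d) and (b). If $w\ge0$ solves the conjugate heat equation $-\partial_sw=\triangle w-Rw$, the maximum principle shows that
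\begin{equation}\label{sup}
s^{m/2}\sup w(\cdot,s)\quad\mbox{is non-decreasing in }s.
\end{equation}
This gives (\ref{kernel}) for $s<t/2$.
\end{proof}

The next estimate is a standard consequence of \cite[Theorem 1.1]{CMZ}. We include a short proof along the same lines.

\begin{lemma}\label{lower}
If $r\le1$ and $R(\cdot,1)\le2r^{-2}$ on $B_1(x,r)$, then $\vol_1B_1(x,r)\ge c\,e^{\N(x,1)}r^m$.
\end{lemma}

\begin{proof}
We may assume $\vol_1B_1(x,r)\le4^m\vol_1B_1(x,r/2)$. Indeed, if this fails, halving $r$ decreases the volume ratio, and it can fail only finitely many times in a row. Then there is a cut-off function $u$ supported in $B_1(x,r)$ with $\int u^2dv_1=1$ and $\int(4|\nabla u|^2+Ru^2)dv_1\le Cr^{-2}$.

Let $w$ solve the conjugate heat equation with $w(1)=u^2$, and put $S(s)=-\int w\log w\,dv_s$. Then $-S'=\int(|\nabla\log w|^2+R)w\,dv_s$ is Perelman's $\mathcal F$-functional, which is non-decreasing in $s$ \cite[\S1]{Pe}. Approximating $u^2$ by $u^2+\epsilon$, we get for $\tau=r^2/2$
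\[
S(1-\tau)\le S(1)+C\le\log\vol_1B_1(x,r)+C.
\]
On the other hand, the concavity of $-w\log w$ and Lemma \ref{bamler}(b),(c) give
\[
S(1-\tau)\ge\int\N_{y,1}(\tau)u^2(y)\,dv_1(y)+\frac m2\log(4\pi e\tau)\ge\N(x,1)+m\log r-C.\qedhere
\]
\end{proof}

\subsection{Entropy along a worldline}

We first adapt the Laplacian estimate of Bamler and Zhang \cite[Lemma 3.1]{BZ1}, so that only the scalar curvature at the point in question enters.

\begin{lemma}\label{laplace}
If $\Box u=0$ and $|\nabla u|\le1$ at time $s\ge0$, then $(\triangle u)^2\le2R+\frac{8m}{t-s}$ pointwise for $t>s$. Consequently
\begin{equation}\label{drift}
\int d_s(x,\cdot)\,d\nu_{x,t;s}\le2\int_s^t\sqrt{R_+(x,t')}\,dt'+6\sqrt{m(t-s)}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $s=0$. Recall that
\[
\Box\triangle u=2\langle\Ric,\nabla^2u\rangle,\qquad\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad\Box R=2|\Ric|^2.
\]
For a constant $a>0$, the function $P=\pm\triangle u+a|\nabla u|^2-\frac R{2a}$ therefore satisfies $\Box P\le-a|\nabla^2u|^2\le-\frac am(\triangle u)^2$.

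We have $P<a+\frac{2m}{at}$ for small $t$. At a first point of equality, $\Box P\ge-\frac{2m}{at^2}$. But there $\pm\triangle u\ge\frac{2m}{at}+\frac R{2a}\ge\frac{7m}{4at}$, so $\Box P\le-\frac{49m}{16at^2}$, a contradiction. Hence
\[
|\triangle u|\le a+\frac1a\Big(\frac R2+\frac{2m}t\Big)\quad\mbox{for every }a>0.
\]
Minimizing in $a$ at each point proves the first claim. For (\ref{drift}), let $u(\cdot,s)$ approximate $d_s(x,\cdot)$ and integrate $\partial_tu(x,\cdot)=\triangle u(x,\cdot)$ in time.
\end{proof}

We now localize Perelman's entropy, as in \cite[\S10]{Pe} and \cite{Zh,Wa,TZ}. A related bound in \cite{CMZ} assumes a global lower bound for $R(\cdot,0)$, which we do not have.

\begin{lemma}\label{start}
Assume {\rm(\ref{initial})} and {\rm(\ref{worldline})} with $r_0=1$. Then
\[
\N(x_0,1)\ge\log\vol_0B_0(x_0,1)-C(m,\Lambda).
\]
\end{lemma}

\begin{proof}
In this proof $C$ may depend on $\Lambda$. Put $\Lambda_1=2\Lambda+6\sqrt m$ and $t_0=(40\Lambda_1)^{-2}$. By (\ref{drift}) and (\ref{harnack}), $|\N(x_0,1)-\N(x_0,t_0)|\le C$. So it suffices to bound $\N(x_0,t_0)$.

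Write $d\nu_s=d\nu_{x_0,t_0;s}=K\,dv_s$ and $\tau=t_0-s$. Choose $\eta\in C_0^\infty(B)$, $B=B_0(x_0,\frac14)$, with $0\le\eta\le1$, $\eta(x_0)=1$ and $|\nabla\eta|\le10$. Let $\Box\varphi=0$ with $\varphi(0)=\eta^2$. Then $0\le\varphi\le1$ and $|\nabla\varphi|\le20$. The number $\alpha=\int\varphi\,d\nu_s$ does not depend on $s$, and (\ref{drift}) gives $\alpha\ge1-20\Lambda_1\sqrt{t_0}=\frac12$. Define
\begin{align*}
I(s)&=\int\big[\tau(2\triangle f-|\nabla f|^2+R)+f-m\big]\varphi\,d\nu_s\\
&=\int\big[\tau(|\nabla f|^2+R)\varphi-2\tau\langle\nabla f,\nabla\varphi\rangle+(f-m)\varphi\big]d\nu_s.
\end{align*}
By \cite[Proposition 9.1]{Pe}, the first bracket times $K$ is a subsolution of the conjugate heat equation. So $I$ is non-decreasing.

At $s=t_0/2$ we have $\tau R\ge-\frac m2$. Lemma \ref{bamler}(d) then gives $\tau\int|\nabla f|^2d\nu_s\le m$, $\tau\int(|\nabla f|^2+R)\varphi\,d\nu_s\le m$, and $\int f\varphi\,d\nu_s\le\alpha\N(x_0,t_0)+C$. Hence
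\begin{equation}\label{I upper}
I(0)\le I(t_0/2)\le\alpha\N(x_0,t_0)+C.
\end{equation}

At $s=0$ put $\psi=\eta\sqrt{K/\alpha}$, so that $\int\psi^2dv_0=1$, and let
\[
\mathcal W=\int\big[t_0(4|\nabla\psi|^2+R\psi^2)-\psi^2\log\psi^2\big]dv_0-\frac m2\log(4\pi t_0)-m.
\]
A direct computation gives
\begin{equation}\label{W upper}
\alpha\mathcal W=I(0)+\int\big(4t_0|\nabla\eta|^2-\eta^2\log\eta^2\big)d\nu_0+\alpha\log\alpha\le I(0)+C.
\end{equation}
By (\ref{initial}), Saloff-Coste's local Sobolev inequality \cite{SC} holds on $B$. With $q=m+1$, it reads
\[
\Big(\fint_B\psi^{\frac{2q}{q-2}}\Big)^{\frac{q-2}q}\le C\fint_B(|\nabla\psi|^2+\psi^2).
\]
Put $E=\int|\nabla\psi|^2dv_0$. Jensen's inequality yields
\[
-\int\psi^2\log\psi^2\ge-\frac{q-2}2\log\int\psi^{\frac{2q}{q-2}}\ge\log\vol_0B-\frac q2\log\big(C(1+E)\big).
\]
The last term is absorbed by $4t_0E+C$, and $R\ge-m$ on $B$. Using the Bishop-Gromov inequality at time $0$, we conclude that $\mathcal W\ge\log\vol_0B_0(x_0,1)-C$. Combine this with (\ref{I upper}) and (\ref{W upper}), and divide by $\alpha$.
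\end{proof}

\section{Distance and Jacobian estimates}

For $y$ outside the cut locus of $x$, let $J=J_t(x,y)$ be the Jacobian of $\exp_x$ at the shortest preimage of $y$. Thus $dv=J\,s^{m-1}ds\,d\xi$ in polar coordinates at $x$. Let $\theta_x(s)$ be the measure of the set of unit vectors at $x$ whose cut distance exceeds $s$. It is non-increasing in $s$, and
\begin{equation}\label{polar}
\int_{\{s_1\le d(x,\cdot)\le s_2\}}J^{-1}dv=\int_{s_1}^{s_2}\theta_x(s)s^{m-1}ds.
\end{equation}

\subsection{A differential inequality for the distance}

Put $\Box_2=\partial_t-\triangle_x-\triangle_y$ on $M\times M$.

\begin{lemma}\label{key}
Let $y\ne x$ lie outside the cut locus of $x$ at time $t$, and put $d=d_t(x,y)$. For every $\lambda>0$,
\begin{equation}\label{key ineq}
d\,\Box_2d\ \ge\ (m-1)\lambda^2+2\lambda\coth\lambda\,\Big(\log J-(m-1)\log\frac{\sinh\lambda}\lambda-(m-1)\Big).
\end{equation}
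\end{lemma}

\begin{proof}
Let $\gamma:[0,d]\to M$ be the minimal geodesic from $x$ to $y$. Put $k=\lambda/d$ and
\[
q(s)=\Ric(\dot\gamma,\dot\gamma)+(m-1)k^2,\qquad a(s)=\frac{\sinh(\lambda-ks)}{\sinh\lambda},\qquad b(s)=\frac{\sinh ks}{\sinh\lambda}.
\]
Let $H(s)$ be the Laplacian of $d_t(x,\cdot)$ at $\gamma(s)$, and put $w=H-(m-1)k\coth ks$. The Riccati inequality $H'+\frac{H^2}{m-1}+\Ric(\dot\gamma,\dot\gamma)\le0$ gives $w'+2k\coth(ks)\,w\le-q$. Hence
\begin{equation}\label{riccati}
w(s)\le-\frac1{\sinh^2ks}\int_0^s\sinh^2(ks')\,q(s')\,ds'.
\end{equation}
Taking $s=d$, and then exchanging $x$ and $y$, we get
\[
-\int_0^db^2q\ge\triangle_yd-(m-1)k\coth\lambda,\qquad-\int_0^da^2q\ge\triangle_xd-(m-1)k\coth\lambda.
\]
Integrating (\ref{riccati}) over $[0,d]$ and changing the order of integration gives
\[
\log J-(m-1)\log\frac{\sinh\lambda}\lambda=\int_0^dw\le-\frac{\sinh\lambda}k\int_0^dab\,q.
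\]
The three weights satisfy the identity $a^2+b^2+2ab\cosh\lambda=1$. Therefore
\[
\partial_td=-\int_0^d\Ric(\dot\gamma,\dot\gamma)=(m-1)k^2d-\int_0^da^2q-\int_0^db^2q-2\cosh\lambda\int_0^dab\,q.
\]
Insert the three inequalities and multiply by $d$.
\end{proof}

\begin{remark}
Equality holds in (\ref{key ineq}) on $\mathbb H_t$ when $\lambda=k_td$. The lemma complements Bamler's inequality $\Box_2d^2\ge-\frac{(m-1)\pi^2}2-4$ \cite[Theorem 3.5]{Ba}. The Jacobian term plays the role of the entropy term in the dimensional Wasserstein contraction of Bolley, Gentil and Guillin \cite{BGG}. The Riccati equation was also the tool in Manning's argument on surfaces \cite{Ma}.
\end{remark}

The cut locus contributes with a favourable sign.

\begin{lemma}\label{distribution}
Let $\Psi(z,t)$ be smooth and non-decreasing in $z$. Then the distribution $\Box_2\Psi(d_t^2,t)$ is bounded below by its pointwise value off the cut locus, which is locally integrable.
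\end{lemma}

\begin{proof}
The function $\Psi(d_t^2,t)$ is locally Lipschitz in all variables, and smooth off a closed null set. Like $d_t^2$, it is locally semiconcave in $(x,y)$, locally uniformly in $t$. So its time derivative has no singular part, and its Laplacian is a measure with nonpositive singular part.
\end{proof}

\subsection{Integral lower bound for the Jacobian}

To use Lemma \ref{key} we must bound $J^{-1}$ from above on average. The trivial bound $\theta_x\le|S^{m-1}|$ is not enough for collapsed flows. We need the fact that few geodesics remain minimal when the volume is small. The proof adapts the Berger-Kazdan inequality \cite{BK} and Croke's use of it \cite{Cr}.

\begin{lemma}\label{croke}
On any closed Riemannian $m$-manifold, for all $z$ and $r,\ell>0$,
\[
\int_{B(z,r)}\int_{B(x,\ell)}J(x,y)^{-1}dv(y)\,dv(x)\le C\big(\vol B(z,r+\ell)\big)^2.
\]
\end{lemma}

\begin{proof}
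Let $\gamma$ be a unit speed geodesic which is minimal beyond length $s$. Put $\mathcal J(a,b)=(b-a)^{m-1}J(\gamma(a),\gamma(b))$. We claim that
\begin{equation}\label{BK}
\iint_{0<a<b<s}(b-a)\,\mathcal J(a,b)\,da\,db\ge c\,s^{m+2}.
\end{equation}

By scaling, take $s=\pi$. Let $Y$ be the normal Jacobi tensor with $Y(0)=0$ and $Y'(0)=I$, in a parallel frame. Write $(\det Y)^{1/(m-1)}=e^\phi\sin$; the function $\phi$ is integrable on $(0,\pi)$. The Jacobi tensor vanishing at $a$ with derivative $I$ is $Y(b)\big(\int_a^b(Y^TY)^{-1}\big)Y(a)^T$. Minkowski's determinant inequality gives
\[
\frac{\mathcal J(a,b)^{\frac1{m-1}}}{\sin(b-a)}\ge\int_a^be^{\phi(a)+\phi(b)-2\phi(u)}\,\frac{\sin a\,\sin b}{\sin(b-a)\sin^2u}\,du.
\]
The weight on the right has integral $1$. Take logarithms, apply Jensen's inequality, and integrate against the probability measure $d\omega=\pi^{-1}\sin(b-a)\,da\,db$ on $\{0<a<b<\pi\}$. The resulting densities of $a$, $b$ and $u$ are $\frac{1+\cos a}\pi$, $\frac{1-\cos b}\pi$ and $\frac1\pi$, so the terms with $\phi$ cancel. Thus
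\[
\int\log\mathcal J\,d\omega\ge(m-1)\int\log\sin(b-a)\,d\omega\ge-C.
\]
Jensen's inequality and $\sin(b-a)\le b-a$ now give (\ref{BK}).

Put $B'=B(z,r+\ell)$. For $s\le\ell$, let $U_s$ be the set of unit vectors based in $B(z,r)$ with cut distance greater than $s$, and let $|U_s|$ be its Liouville measure. Integrate (\ref{BK}) over $U_s$. For each fixed $a$, use the invariance of the Liouville measure under the geodesic flow, and polar coordinates at $\gamma(a)$. This gives
\[
c\,s^{m+2}|U_s|\le s\iint_{(B'\times B')\cap\{d<s\}}d(p,q)\,dv(p)\,dv(q).
\]
By (\ref{polar}), the integral in the lemma equals
\[
\int_0^\ell|U_s|s^{m-1}ds\le C\iint_{B'\times B'}d(p,q)\int_{d(p,q)}^\infty s^{-2}ds\,dv\,dv=C(\vol B')^2.\qedhere
\]
\end{proof}

Along a Ricci flow on $[0,1]$ define
\[
Q_t(p)=t^{-m/2}\int_{B_t(p,\sqrt t)}J_t(p,\cdot)^{-1}dv_t.
\]
By (\ref{polar}), $\theta_p(s)\le mQ_t(p)$ for $s\ge\sqrt t$. Splitting the integral at $\sqrt t$, we get
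\begin{equation}\label{annulus}
\int_{\{s_1\le d_t(p,\cdot)\le s_2\}}J_t^{-1}dv_t\le(1+s_2^m-s_1^m)\,Q_t(p).
\end{equation}

\begin{corollary}\label{Q}
For every $x\in M$,
\[
\int_0^1\int_M\log_+\big(e^{-\N(x,1)}Q_t\big)\,d\nu_{x,1;t}\,dt\le C.
\]
\end{corollary}

\begin{proof}
Fix $t\in(0,1)$ and put $t'=\min(2t,1)$. For $x'\in M$ write $\nu'=\nu_{x',t';t}$ and $N'=\N(x',t')$. By Lemma \ref{bamler}(a) there is a point $z$ with $\int d_t^2(z,\cdot)\,d\nu'\le Ct$. Then $|\N(z,t)-N'|\le C$ by (\ref{harnack}). By (\ref{kernel}), the density of $\nu'$ is at most $Ce^{-N'}(t(1-t))^{-m/2}$. So Lemma \ref{croke} and Lemma \ref{bamler}(e) give, for integers $i\ge1$,
\[
\int_{B_t(z,i\sqrt t)}e^{-N'}Q_t\,d\nu'\le e^{C_1i^2}(1-t)^{-m/2},\qquad C_1=C_1(m).
\]
Let $\chi=(C_1+1)i^2$ on the annulus $(i-1)\sqrt t\le d_t(z,\cdot)<i\sqrt t$. Then $\int\chi\,d\nu'\le C$ and $\int e^{-N'-\chi}Q_t\,d\nu'\le(1-t)^{-m/2}$. Since $\log_+X\le\chi+\log(1+e^{-\chi}X)$, Jensen's inequality gives
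\[
\int\log_+\big(e^{-N'}Q_t\big)d\nu'\le C+\log\big(1+(1-t)^{-m/2}\big).
\]
Now average over $x'$, using $\nu_{x,1;t}=\int\nu'\,d\nu_{x,1;t'}(x')$. By (\ref{harnack}) and Lemma \ref{bamler}(a), replacing $N'$ by $\N(x,1)$ costs at most
\[
\int|\N(x',t')-\N(x,1)|\,d\nu_{x,1;t'}(x')\le Ct^{-1/2}.
\]
Both bounds are integrable over $0<t<1$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{BG}}

By scaling, we may assume that the flow is defined on $[0,1]$. Both theorems come from the following estimate.

\begin{proposition}\label{barrier}
Let $\mu$ be a probability measure supported in $\{d_1(x,\cdot)\le\rho\}$, and put $\mu_t=\int\nu_{y,1;t}\,d\mu(y)$. If
\begin{equation}\label{density}
d\mu_t\le\Theta\,\big(t(1-t)\big)^{-m/2}dv_t\quad\mbox{for }0<t<1,
\end{equation}
then $\Theta\,e^{\N(x,1)+h\rho}\ge c(m)$.
\end{proposition}

\begin{proof}
Let $a=a(m)\ge1$ be a constant to be chosen. The constants $C$ below do not depend on $a$. Replacing $\rho$ by $\max(\rho,a)$ only changes $c(m)$, so we assume $\rho\ge a$. On $M\times M\times[0,1]$ define
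\[
Z=\frac{d_t^2-\rho^2t}{a\rho}+1-t,\qquad\Sigma_t=\{0\le Z(\cdot,\cdot,t)\le1\}.
\]
Then $\Sigma_t=\{s_1\le d_t\le s_2\}$, where $s_2^2=(\rho^2+a\rho)t\le2\rho^2$ and $s_2^2-s_1^2\le a\rho$. Hence
\begin{equation}\label{shell}
1+s_2^m-s_1^m\le Ca\rho^{m-1},\qquad|\nabla Z|^2=\frac{8d_t^2}{a^2\rho^2}\le\frac{16}{a^2}\quad\mbox{on }\Sigma_t.
\end{equation}

Apply Lemma \ref{key} with the constant $\lambda=\rho/\sqrt{2(m-1)}$. For this choice,
\[
2(m-1)\lambda^2=\rho^2,\qquad(m-1)\lambda=h\rho.
\]
Put $\beta=4\lambda\coth\lambda$, so that $c\rho\le\beta\le C\rho$. Since $\Box_2d^2=2d\,\Box_2d-4$, the terms $\rho^2$ cancel and we obtain, almost everywhere,
\[
\Box_2Z\ge-\frac\beta{a\rho}\log\frac{J_*}J,\qquad\log J_*=(m-1)\Big(1+\log\frac{\sinh\lambda}\lambda\Big)+\frac{4+a\rho}\beta.
\]
Note that
\begin{equation}\label{J star}
J_*\le e^{Ca}\rho^{1-m}e^{h\rho}.
\end{equation}

Fix a smooth non-decreasing function $\Phi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. By Lemma \ref{distribution} and (\ref{shell}),
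\[
\Box_2\Phi(Z)\ge\Phi'\,\Box_2Z-\Phi''\,|\nabla Z|^2\ge-\frac Ca\,1_{\Sigma_t}\log_+\frac{J_*}J-\frac C{a^2}
\]
in the sense of distributions, where the middle expression is taken pointwise. Write $\nu_t=\nu_{x,1;t}$ and $G(t)=\iint\Phi(Z)\,d\nu_t\,d\mu_t$. We have $G(0)=1$, because $Z\ge1$ at time $0$. We have $G(t)\to0$ as $t\to1$, because $Z\le0$ at time $1$ on the support of $\delta_x\otimes\mu$. Since $\nu_t\otimes\mu_t$ solves the conjugate heat equation on $M\times M$, it follows that
\begin{equation}\label{crossing}
1\le\frac C{a^2}+\frac Ca\int_0^1\iint_{\Sigma_t}\log_+\frac{J_*}J\,d\nu_t\,d\mu_t\,dt.
\end{equation}

Fix $p\in M$ and integrate first in the second variable $q$. Use Jensen's inequality, (\ref{density}), (\ref{annulus}), (\ref{shell}) and (\ref{J star}). The powers of $\rho$ cancel, and we get
\begin{align*}
\int_{\{q:(p,q)\in\Sigma_t\}}\log_+\frac{J_*}J\,d\mu_t
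&\le\log\Big(1+e^{C_2a}\,\Theta\,e^{h\rho}\big(t(1-t)\big)^{-m/2}Q_t(p)\Big)\\
&\le\log(1+X)+\frac m2\log\frac1{t(1-t)}+\log_+\big(e^{-\N(x,1)}Q_t(p)\big),
\end{align*}
where $C_2=C_2(m)$ and $X=e^{C_2a}\Theta\,e^{\N(x,1)+h\rho}$. By Corollary \ref{Q}, (\ref{crossing}) becomes
\[
1\le\frac{C_3}a\big(1+\log(1+X)\big),\qquad C_3=C_3(m)\ge1.
\]
Choosing $a=2C_3$ gives $X\ge1$.
\end{proof}

\begin{corollary}
For all $x,y\in M$ and $\rho>0$,
\begin{gather}
|\N(x,1)-\N(y,1)|\le h\,d_1(x,y)+C,\label{sharp nash}\\
\vol_1B_1(x,\rho)\le C\,e^{\N(x,1)+h\rho}.\label{sharp volume}
\end{gather}
\end{corollary}

\begin{proof}
For (\ref{sharp nash}) take $\mu=\delta_y$. By (\ref{kernel}), condition (\ref{density}) holds with $\Theta=Ce^{-\N(y,1)}$. For (\ref{sharp volume}) let $\mu$ be the normalized volume measure of $B_1(x,\rho)$. By (\ref{sup}), condition (\ref{density}) holds with $\Theta=1/\vol_1B_1(x,\rho)$.
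\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r_0=1$. By Lemma \ref{lower}, (\ref{sharp nash}) and Lemma \ref{start},
\[
\frac{\vol_1B_1(x,r)}{r^m}\ge c\,e^{\N(x,1)}\ge c\,e^{-hA}e^{\N(x_0,1)}\ge c(m,\Lambda)\,e^{-hA}\vol_0B_0(x_0,1).\qedhere
\]
\end{proof}

To verify Remark \ref{history}, normalize $[-r_0^2,r_0^2]$ to $[0,1]$. Lemma \ref{bamler}(e), (\ref{harnack}) and (\ref{drift}) give
\[
\vol_{1/2}B_{1/2}(x_0,2^{-1/2})\le Ce^{\N(x_0,1/2)}\le e^{C(1+\Lambda)}e^{\N(x_0,1)}.
\]
This replaces Lemma \ref{start} in the proof above.

\begin{proof}[Proof of Theorem \ref{BG}]
Let $T=1$. Up to dimensional factors, $V_1(r)$ equals $r^m$ for $r\le1$ and $e^{hr}$ for $r\ge1$. If $r\le1\le\rho$ and $R\le2r^{-2}$ on $B_1(x,r)$, then Lemma \ref{lower} and (\ref{sharp volume}) give
\begin{equation}\label{middle}
\vol_1B_1(x,\rho)\le Ce^{h\rho}r^{-m}\vol_1B_1(x,r).
\end{equation}
This settles the case $r\le1\le\rho$. If $\rho\le1$, restrict the flow to $[1-\rho^2,1]$, normalize this interval to $[0,1]$, and apply (\ref{middle}) with radii $r/\rho$ and $1$.

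If $r\ge1$, let $\{y_i\}$ be a maximal $1$-separated subset of $\{d_1(x,\cdot)\le r-\frac12\}$. The balls $B_1(y_i,\frac12)$ are disjoint and lie in $B_1(x,r)$, where $R\le2$. The balls $B_1(y_i,\rho-r+2)$ cover $B_1(x,\rho)$. Summing (\ref{middle}) over $i$ gives
\[
\vol_1B_1(x,\rho)\le Ce^{h(\rho-r)}\vol_1B_1(x,r).
\]
This proves (\ref{BG ineq}). The last assertion follows by letting $r\to0$.
\end{proof}

\section{Weighted volume and volume entropy}

Fix $b\ge0$, and put $k=k_{t+b}$ and $u=k\,d_t(x,y)$. Note that $\dot k=-(m-1)k^3$. Apply Lemma \ref{key} with $\lambda=u$, and use $\log z\ge1-1/z$. With $\bar J=(\sinh u/u)^{m-1}$, we get
\[
\Box_2u\ge-2k^2\coth u\,\big(m-2+\bar J/J\big),\qquad|\nabla u|^2=2k^2.
\]
Let $p(u,t)>0$ be smooth, even in $u$, and non-increasing for $u\ge0$. Then $p$ is a smooth function of $(d_t^2,t)$, and Lemma \ref{distribution} applies to $-p$. It gives
\[
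\Box_2p\le\mathcal Lp+2k^2|p'|\coth u\;\bar J/J,\qquad\mathcal Lp=\partial_tp-2k^2\big(p''+(m-2)\coth u\;p'\big).
\]
Put $F(x,t)=k^m\int_Mp\,dv_t(y)$. In polar coordinates, $k^m\bar JJ^{-1}dv=\sinh^{m-1}u\,du\,d\xi$. Integrating in $y$, we obtain in the sense of distributions
\begin{equation}\label{weighted}
\begin{split}
\Box F\le{}&k^m\int\Big(\mathcal Lp-\Big(R+\frac m{2(t+b)}\Big)p\Big)dv_t\\
&+2k^2|S^{m-1}|\int_0^\infty|p'|\coth u\,\sinh^{m-1}u\,du.
\end{split}
\end{equation}
The maximum principle applies to such inequalities, by pairing with the conjugate heat kernel.

\begin{proof}[Proof of Theorem \ref{exact}]
Take $b=0$ and $t_1=Te^{-(m-1)\sigma}$. For $t_1<t\le T$, let $p(u,t)=p_{\sigma(t)}(u)$ with $\sigma(t)=\frac1{m-1}\log\frac t{t_1}$. Then $\sigma(T)=\sigma$ and $\dot\sigma=2k^2$, so $\mathcal Lp=0$. The hyperbolic heat kernel is decreasing in $u$ and is bounded by the Euclidean one, $(4\pi\sigma)^{-(m-1)/2}e^{-u^2/4\sigma}$; see \cite{CY}.

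The model quantity is $\bar F(t)=|S^{m-1}|\int_0^\infty p\,\sinh^{m-1}u\,du$. An integration by parts shows that $\bar F'(t)$ is exactly the last term of (\ref{weighted}). Since $R\ge-\frac m{2t}$, we get $\Box(F-\bar F)\le0$. As $t\to t_1$, both $F$ and $\bar F$ are $O(\sqrt{\sigma(t)})$ uniformly, because an $(m-1)$-dimensional kernel is integrated in dimension $m$. Hence $F\le\bar F$ at time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Fix $T$ and $\alpha>m-1$. Choose any $b>0$ with $(m-1)k_b>\Ent(g(0))$. On the universal cover $\widetilde M$ we use
\[
p=\big(e^{\alpha v}+\epsilon e^{\alpha'v}\big)^{-1},\qquad v=\sqrt{1+u^2},\qquad\epsilon>0.
\]
Here $\alpha'>\alpha$ is so large that $\alpha'k$ exceeds the growth rate given by Bishop's inequality and a lower Ricci bound on $M\times[0,T]$.

In this proof $C$ may depend on the flow, $b$, $\alpha$ and $\alpha'$, but not on $\epsilon$. We have $|p''|+|p'|\coth u\le Cp$ and $p\le e^{-\alpha u}$. By the choice of $\alpha'$, $p$ and its derivatives are integrable over $\widetilde M$, uniformly in $(x,t)$. So, using cut-off functions in $y$, (\ref{weighted}) holds for $F_\epsilon=k^m\int_{\widetilde M}p\,dv_t$. This function descends to $M$, and
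\[
\Box F_\epsilon\le CF_\epsilon+C.
\]
Also $F_\epsilon(\cdot,0)\le C$, because $\alpha k_b>\Ent(g(0))$. Hence $F_\epsilon(\cdot,T)\le C$. Letting $\epsilon\to0$ gives $\int_{\widetilde M}e^{-\alpha v}dv_T<\infty$, so $\Ent(g(T))\le\alpha k_{T+b}$. Letting $\alpha\to m-1$, we get
\[
\Ent(g(T))^{-2}\ge\frac{2(T+b)}{m-1}.
\]
Finally, let $\frac{2b}{m-1}$ increase to $\Ent(g(0))^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{schoen}]
By Besson, Courtois and Gallot \cite{BCG}, every metric $g'$ on $M$ satisfies $\Ent(g')^m\vol(M,g')\ge(m-1)^m\vol(M,g_{hyp})$. With Theorem \ref{entropy} this gives
\[
\vol_TM\ge\big(2(m-1)T\big)^{m/2}\vol(M,g_{hyp}).
\]
On the other hand, $R(\cdot,t)\ge-\frac{m(m-1)}{1+2(m-1)t}$, so $\vol_TM\le(1+2(m-1)T)^{m/2}\vol_0M$.
\end{proof}

\section{Further discussions on optimality}

\subsection{The constant}

\begin{proposition}\label{sharp}
For every $m\ge2$ and $A\ge1$ there are a flow and a ball satisfying the hypotheses of Theorem \ref{TZ} with $r_0=1$, such that
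\[
r^{-m}\vol_1B_1(x,r)\le C(m)\,e^{-hA}\vol_0B_0(x_0,1).
\]
\end{proposition}

\begin{proof}
For bounded $A$ a flat torus will do. For large $A$ we join two flat pieces of very different widths by a steep neck, which the flow opens into a hyperbolic cusp.

\smallskip\noindent\emph{The flow.} Put $n=m-1$ and $k=(2n)^{-1/2}$, so that $nk=h$. On $S^1\times\mathbb R^n/(4\mathbb Z)^n$ consider metrics $ds^2+e^{2u}g_{flat}$, where $s$ is arclength on $S^1$. By symmetry the Ricci flow preserves this form. With $p=u_s$,
\[
\Box u=0,\qquad\Box p=-np^3,\qquad R=-2n\triangle u+n(n-1)p^2,
\]
where $\triangle u=p_s+np^2$. The sectional curvatures of the coordinate planes are $-p_s-p^2$ and $-p^2$.

The maximum principle gives $p^2\le k^2/t$. Lemma \ref{laplace}, applied on $[t/2,t]$ to a multiple of $u$, gives $(\triangle u)^2\le\frac Ct(|\triangle u|+\frac1t)$. Thus $|Rm|\le C/t$, and the flow exists for all time. Since $\int R\,dv\ge0$, the total volume is non-increasing.

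\smallskip\noindent\emph{The initial metric.} Let $S^1$ be the double of $I=[0,2D+1]$, and let $L\ge4$. Take $u(\cdot,0)$ symmetric under the reflection and non-decreasing on $I$. Let it equal $-L$ on $[0,D]$ and $0$ on $[D+1,2D+1]$, with $p\ge\sqrt L$ wherever $1-L\le u\le-1$. Then $p\ge0$ on $I$ for all time. Let $x_0$ lie over the right end of $I$.

We use Perelman's pseudolocality theorem \cite[Theorem 10.3]{Pe} in the following form: if $B_0(y,\ell)$ is Euclidean, then $|Rm|(y,t)\le(\epsilon\ell)^{-2}$ for $t\le(\epsilon\ell)^2$, where $\epsilon=\epsilon(m)$. Apply it on a large finite cover of the torus. For a suitable $D=D(m)$ and $t\le1$, we get $|\Ric|\le1$ on $B_0(x_0,1)$ and over both ends of $I$. So (\ref{TZ hyp}) holds. Also $|u_t|\le1$ at the ends, so $u\le1-L$ at the left end and $u\ge-1$ at the right end.

\smallskip\noindent\emph{A lower barrier for $p$.} Define
\[
E=\frac{\cosh(u+L/2)}{\cosh(L/2-1)},\qquad\underline p=\frac{k(1-E)}{\sqrt{t+1/L}}.
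\]
Then $\underline p\le p$ at $t=0$ and at the ends of $I$. Where $\underline p>p$, we have $0<E<1$ and $p^2<\underline p^2$. There
\[
\Box\underline p=-\frac{\underline p}{2(t+1/L)}+\frac{kEp^2}{\sqrt{t+1/L}}\le\frac{k^2\underline p}{t+1/L}\big(-n+E(1-E)\big)\le-n\underline p^3,
\]
because $E(1-E)\le nE(2-E)$. So $\Box(\underline p-p)<0$ wherever $\underline p>p$. Hence $p\ge\underline p$ on $I\times[0,1]$.

\smallskip\noindent\emph{The final time.} At time $1$, the part of $I$ where $2-L\le u\le-2$ has length at most
\[
\frac{\sqrt{1+1/L}}k\int_{2-L}^{-2}\frac{du}{1-E}\le\frac Lk+C,
\]
since $E\le2/e$ there and $\int E\,du\le2$. The part where $u\ge-2$ has length at most $e^{2n}(2D+1)$, by the bound on the total volume. So there is a point $x$ with $u(x,1)=2-L$ and $d_1(x_0,x)\le L/k+C_4$, where $C_4=C_4(m)$.

Choose $r=r(m)\le1$ with $R(\cdot,1)\le r^{-2}$, and take $L=k(A-C_4-1)$. Then $B_1(x,r)\subset B_1(x_0,A)$. Since $|p|\le k$ at time $1$,
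\[
\vol_1B_1(x,r)\le Ce^{-nL}\le Ce^{-hA},
\]
while $B_0(x_0,1)$ is a Euclidean unit ball.
\end{proof}

\subsection{The hypotheses}

\begin{proposition}\label{necessary}
If either {\rm(\ref{initial})} or {\rm(\ref{worldline})} is omitted from Theorem \ref{main}, then {\rm(\ref{comparison})} fails for every $\kappa>0$, already with $A=1$.
\end{proposition}

\begin{proof}
For (\ref{initial}), take $g(t)=2(m-1)(t+\epsilon)g_{hyp}$ on a closed hyperbolic manifold of sufficiently large injectivity radius. Then $R<0$. As $\epsilon\to0$, $\vol_0B_0(x_0,1)=V_\epsilon(1)\to\infty$, while $\vol_1B_1(x_0,1)\le V_1(1)$.

For (\ref{worldline}) it suffices to treat $m=2$ and then multiply by a fixed flat torus. We let a cap retreat into a thin cylinder. Write a rotationally symmetric flow on $S^2$ of initial area $12\pi$ as $W^{-1}d\zeta^2+Wd\vartheta^2$. Here $2\pi(\zeta-2t)$ is the area measured from the pole $x_0$. The flow exists for $t<3/2$, and
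\[
W_t=WW_{\zeta\zeta}-W_\zeta^2\quad\mbox{on }2t\le\zeta\le6-2t,
\]
with $W=0$ at both ends. For small $\delta>0$, a direct computation shows that
\[
\overline W=\delta^2+e^{t-(\zeta-1)/\delta},\qquad\underline W=\delta^2\big(1-e^{-2(\zeta-2t)/\delta^2}\big)\big(1-e^{-2(6-2t-\zeta)/\delta^2}\big)
\]
are a solution and a subsolution, respectively. Choose smooth initial data between them, with $W=2\zeta$ on $[0,\frac12]$ and $W=2(6-\zeta)$ near $6$. Then $B_0(x_0,1)$ is a flat unit disc, and $\underline W\le W\le\overline W$ for $t\le1$.

At time $1$ take $x$ with $\zeta(x)=2+\delta^{3/2}$. The lower barrier gives $d_1(x_0,x)\le C\sqrt\delta$. Multiply $W$, $\zeta-\zeta(x)$ and $t-1$ by $\delta^{-2}$; the equation is unchanged. By the barriers, the rescaled $W$ tends to $1$ locally uniformly as $\delta\to0$. The convergence is smooth by interior estimates for the equation $(1/W)_t=(\log(1/W))_{\zeta\zeta}$. So $(S^2,\delta^{-2}g(1),x)$ converges smoothly to a flat cylinder.

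Given $N$, put $r=N\delta$. For small $\delta$, we have $B_1(x,r)\subset B_1(x_0,1)$ and $R\le r^{-2}$ on this ball, but $r^{-2}\vol_1B_1(x,r)\le C/N$.
\end{proof}

The exponent and the model space are thus optimal, but we have not determined the dimensional factors. Theorem \ref{exact} suggests that Bishop's inequality holds along Ricci flow with no loss at all.

\begin{conjecture}
For every Ricci flow $g(t)$, $0\le t\le T$, on a closed manifold, $\vol_TB_T(x,\rho)\le V_T(\rho)$ for all $x$ and $\rho$.
\end{conjecture}

For $m=2$ this is the classical inequality, since then $\Ric\ge-\frac1{2T}$. Our method does not reach it in higher dimensions: the weight in Section 5 solves a forward heat equation, so it cannot end as the characteristic function of a ball.

\end{document}
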